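# On the localization of height functions with generic slope in $d\ge 3$, and a massless phase

Claude

*Autonomous unpublished manuscript*

**Abstract.** Sheffield conjectured that integer-valued height functions with convex interactions are localized at every slope when $d\ge3$. Adhikari, Gheissari and Peled recently proved this at low temperature for slopes with two vanishing coordinates. We prove localization for every slope outside an explicit set of Hausdorff dimension zero, once the temperature exceeds a threshold depending on the slope. The result covers the integer-valued Gaussian free field and a neighborhood of it, with no symmetry assumption.

We also show that these localized states are massless. Their scaling limit is a Gaussian free field, and correlations in their extremal components are not summable. In particular, there is a phase transition between two localized phases of the same slope.

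## 1. Introduction

Fix $d\ge3$ and convex functions $V_1,\dots,V_d:\mathbb Z\to\mathbb R\cup\{\infty\}$ which tend to infinity at $\pm\infty$. We study height functions $\phi:\mathbb Z^d\to\mathbb Z$ with formal Hamiltonian
$$H(\phi)=\sum_{x\in\mathbb Z^d}\sum_{i=1}^d V_i(\phi_{x+e_i}-\phi_x).$$
A slope $s\in\mathbb R^d$ is *localized* if some Gibbs measure on height functions has an ergodic gradient with mean $s$. Sheffield [14, Section 10.2.2] conjectured that all slopes are localized when $d\ge3$. Adhikari, Gheissari and Peled [2] confirmed this when two coordinates of $s$ vanish and the corresponding interactions are even and at low temperature. Their proof uses reflections in those two directions, so it concerns a set of slopes of codimension two.

We treat generic slopes. Let $\|\cdot\|$ denote the $\ell^\infty$-distance to $\mathbb Z^d$. Our assumption on the slope is that, for some $\gamma\in(0,\frac12]$,
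$$\|qs\|\ge\gamma e^{-\sqrt q}\qquad\text{for all integers }q\ge1.\tag{NR}$$
This holds, for instance, as soon as one coordinate of $s$ is Diophantine. Our assumption on the interactions is that, for small $\beta>0$ and $\varepsilon\ge0$,
$$\big|e^{\beta m^2/2-V_i(m)}-1\big|\le\varepsilon\, e^{\beta(m-s_i)^2/1000}\qquad\text{for all }m\in\mathbb Z,\ 1\le i\le d.\tag{HT}$$
Given $s$ and $\varepsilon>0$, each of the following satisfies (HT) for all small $\beta$.

(a) The integer-valued Gaussian free field, $V_i(m)=\beta m^2/2$. Here one may take $\varepsilon=0$.

(b) $V_i=\beta U_i$, where the $U_i$ are convex and $U_i(m)/m^2\to\frac12$ as $|m|\to\infty$. They need not be even.

(c) The $|\nabla\phi|^p$ models $V_i(m)=\frac12|\sqrt\beta m|^p$ with $2\le p\le p_0(\varepsilon)$, and the Lipschitz models obtained from (a) by forbidding $|m|>M/\sqrt\beta$, with $M\ge M_0(\varepsilon)$.

### 1.1. Main results

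#### 1.1.1. Localization

A slope satisfying (NR) has an irrational coordinate. It therefore carries a unique ergodic minimal gradient Gibbs measure $\mu_s^\nabla$ (see Section 2.1).

**Theorem 1.1 (Localization).** *There is $C_*=C_*(d)$ such that the following holds. Assume (NR) and (HT) with*
$$\max\{\varepsilon,e^{-1/\beta}\}\le\gamma^{C_*}.\tag{1.1}$$
*Then $\mu_s^\nabla$ is the gradient of a Gibbs measure $\mu_s$, so $s$ is localized. Under $\mu_s$,*
$$\phi_x=s\cdot x+h+\tilde\phi_x,$$
*where $h$ is tail measurable and uniform on $[0,1)$, and $\tilde\phi$ is a stationary centered field with $\mathbb E\tilde\phi_0^2\le C_*/\beta$.*

**Corollary 1.2 (Almost every slope).** *There is a set $\mathcal N\subset\mathbb R^d$ of Hausdorff dimension zero such that, in examples (a) and (b), every $s\notin\mathcal N$ is localized for all sufficiently small $\beta$. For the integer-valued Gaussian free field at a fixed small $\beta$, all slopes in $[0,1]^d$ outside a set of measure $e^{-c(d)/\beta}$ are localized.*

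We do not prove the full conjecture. In particular, the argument does not reach rational slopes, low temperatures or the solid-on-solid interaction.

#### 1.1.2. Structure of the sloped state

The states constructed in [2] are rigid, with exponentially decaying correlations. Ours are of a different kind. For $f:\mathbb R^d\to\mathbb R$, put $f_r(x)=r^{-(d+2)/2}f(x/r)$ and $\hat f(k)=\int f(x)e^{-ik\cdot x}dx$.

**Theorem 1.3 (Scaling limit).** *Under the assumptions of Theorem 1.1, there is a positive definite matrix $a$ such that, for every Schwartz function $f$, as $r\to\infty$,*
$$\sum_xf_r(x)\tilde\phi_x\ \longrightarrow\ N\Big(0,\ \frac1\beta\int\frac{|\hat f(k)|^2}{k\cdot ak}\frac{dk}{(2\pi)^d}\Big)$$
*in distribution and in variance.*

The extremal components of $\mu_s$ are obtained by conditioning on $h$ [14, Section 8.7]. Set
$$\chi=\sum_x\mathbb E\big|\mathrm{Cov}(\phi_0,\phi_x\mid h)\big|.$$

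**Theorem 1.4 (No mass gap).** *Under the assumptions of Theorem 1.1, $\chi=\infty$.*

Consider the integer-valued Gaussian free field at a slope $(0,0,s_3,\dots,s_d)\notin\mathcal N$. For large $\beta$, the exponential tails and exponential decay in [2, Theorem 1.4] give $\chi<\infty$. For small $\beta$ we have $\chi=\infty$. The model thus has a phase transition at this slope, although it is localized in both regimes.

### 1.2. Related work

*Zero slope.* Localization at all temperatures is known for several even interactions, by comparison with real-valued fields; see [9] and the survey in [2]. In $d=3$, Göpfert and Mack [11] proved that the high-temperature integer-valued Gaussian free field has a mass gap and positive step free energy. Tomar [16] recently proved the corresponding area law for the Wilson action. By [11], Theorems 1.3 and 1.4 need some arithmetic condition on $s$.

*Non-zero slope.* Apart from [2] and the special integer slopes discussed there, we know of no localization result in the literature for $d\ge3$. In $d=2$, non-integer slopes are delocalized [14]; see [12] for a scaling limit of a tilted surface.

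*Incommensurate phases.* Gapless phases at irrational tilt were predicted for $(2+1)$-dimensional height models by Fradkin, Huse, Moessner, Oganesyan and Sondhi [10]. A zero-temperature counterpart is Moser's stability theorem for minimal foliations [13]. The transition above is a thermal analogue of the Aubry transition [3].

*Methods.* We use a polymer renormalization group in the tradition of Brydges and Yau [8], with a finite-range decomposition [7] built from polynomials as in [4]. Tuning the Gaussian part is standard for gradient models [1], and our first smoothing step follows [5]. The idea that a Diophantine condition makes quasi-periodic terms irrelevant appears for fermions in [6].

### 1.3. Proof ideas

*Challenges.* At a generic slope there is no reflection positivity and no known comparison with the real-valued field. After smoothing, integrality becomes a potential with harmonics $e^{2\pi iq(\varphi_x/\sqrt\beta+s\cdot x)}$. These are relevant by power counting, and at zero slope they do generate a mass.

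*Oscillation.* At scale $\ell$ the field varies slowly. Averaging the $q$-th harmonic over a cube of side $\ell$ then gains a factor $(\ell\|qs\|)^{-1}$. A fixed grid of blocks would obscure this cancellation, so we spread each polymer over all nearby cubes. This preserves covariance under every lattice translation. Large $q$ is handled by shrinking a strip of analyticity, as in KAM theory.

*Large fields.* We smooth the field once more at each step than is customary. A plain Dirichlet energy can then serve as the large-field weight.

*From free energy to fluctuations.* The flow shows that the field at scale $\ell$ has vanishing relative entropy per block with respect to a Gaussian field. A transport inequality turns this into a coupling, from which all three theorems follow.

## 2. Background and a real-valued representation

### 2.1. Sloped-periodic measures

Let $\bar s=\lfloor ns\rfloor/n$. The sloped-periodic measure of side $n$ is supported on functions satisfying $\phi_{x+ne_i}=\phi_x+n\bar s_i$, modulo additive constants. Its weight is $e^{-H}$, with $H$ summed over one period.

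**Theorem 2.1 (Sheffield).** *Suppose $s\notin\mathbb Q^d$ lies in the interior of the set of admissible slopes. There is a unique ergodic gradient Gibbs measure $\mu_s^\nabla$ of slope $s$ with minimal specific free energy. The sloped-periodic measures converge to it as $n\to\infty$.*

This combines Lemma 4.2.6, Corollary 6.1.5, Lemmas 8.2.7–8.2.8 and Corollary 8.7.6 of [14]; see also [2, Section 2.5]. Our slope is interior, since (HT) and (1.1) make $V_i(m)$ finite for $|m-s_i|\le2$.

### 2.2. Notation

Until Section 6 we work on $\mathbb T=(\mathbb Z/n\mathbb Z)^d$, with $n$ a large power of $2$. We write $B(x,r)$ for an $\ell^\infty$-ball and $\theta_z\varphi=\varphi(\cdot+z)$. The forward gradient is $\nabla$, and $\Delta=\nabla^*\nabla\ge0$. The quantity $\|\nabla\varphi\|_X$ is the $\ell^2$-norm over edges with both endpoints in $X$. Translation-invariant operators are identified with their Fourier symbols, which are functions of $k\in[-\pi,\pi]^d$. Constants $C,c$ depend only on $d$.

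### 2.3. Smoothing

The field $u_x=\sqrt\beta(\phi_x-\bar s\cdot x)$ lives on $\mathbb T$ and is defined modulo constants in $\sqrt\beta\mathbb Z$. Its weight is proportional to
$$e^{-\frac12\langle u,\Delta u\rangle}\prod_x(1+w_x),\qquad 1+w_x=\prod_ie^{\frac\beta2(\nabla_i\phi(x))^2-V_i(\nabla_i\phi(x))}.$$
Let $\sigma^2=1/(8d)$ and $S=1-\sigma^2\Delta\in[\frac12,1]$. Given $u$, let $\varphi$ be Gaussian with mean $Su$ and covariance $\sigma^2S$. Completing the square shows that the joint weight is
$$\exp\Big(-\tfrac12\langle\varphi,\Delta S^{-1}\varphi\rangle-\tfrac1{2\sigma^2}\|u-\varphi\|_2^2\Big)\prod_x(1+w_x).$$

Let $b$ be a real symmetric $d\times d$ matrix with operator norm $|b|\le\frac12$, to be chosen in Section 5. Put
$$D=\Delta+S\,\nabla^*b\nabla .$$
This operator has range $2$ and satisfies $\frac12\Delta\le D\le\frac32\Delta\le6d$. Summing over $u$ by Poisson's formula, we find that $\varphi$ has density proportional to $e^{-\frac12\langle\varphi,DS^{-1}\varphi\rangle}Z_0(\varphi)$, where
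$$Z_0(\varphi)=\prod_x(1+w'_x)\cdot\mathbf E_\varphi\prod_x(1+w_x),\qquad 1+w'_x=\vartheta(\varphi_x+\sqrt\beta\,\bar s\cdot x)\,e^{\frac12\nabla\varphi(x)\cdot b\nabla\varphi(x)},\tag{2.1}$$
$$\vartheta(t)=\sum_{q\in\mathbb Z}e^{-2\pi^2\sigma^2q^2/\beta+2\pi iqt/\sqrt\beta}.$$
Under $\mathbf E_\varphi$, the variables $u_x\in\sqrt\beta(\mathbb Z-\bar s\cdot x)$ are independent, with weights proportional to $e^{-(u_x-\varphi_x)^2/2\sigma^2}$.

Our small parameter is $\eta=(\varepsilon+e^{-\sigma^2/\beta})^{1/2}$. For small $\beta$ we have $|\vartheta(t)-1|\le\eta^2$ on $|\mathrm{Im}\,t|\le1$.

## 3. Scale decomposition and polymer activities

### 3.1. The Gaussian decomposition

Let $L=L(d)$ be a large power of $2$. Put $\ell_j=L^j$ and $\nu_j=(n/\ell_j)^d$. Let $N$ be the largest integer with $100d\ell_N\le n$. Define a polynomial $p_\ell$ of degree $d(\ell-1)$ by
$$p_\ell(6d\sin^2t)=\Big(\frac{\sin\ell t}{\ell\sin t}\Big)^{2d},$$
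and set
$$P_j=p_{\ell_{j+1}}(D),\qquad T_j=P_0\cdots P_{j-1},\qquad G_j=\frac{ST_j^2}{D},\qquad\Gamma_j=ST_j^2\,\frac{1-P_j^4}{D}.$$
Here $T_0=1$, and $G_j$ acts only on non-zero modes. The last fraction is a polynomial in $D$, so $\Gamma_j\ge0$ has range at most $10d\ell_{j+1}$. The definition of $p_\ell$ gives
$$0\le P_j\le\min\{1,C(\ell_{j+1}|k|)^{-2d}\},\qquad1-T_j\le C\ell_j^2\Delta,\qquad\sum_kT_j^2\le C\nu_j.\tag{3.1}$$

The kernel of $P_j$ is real and even, sums to one, and is supported in $B(0,2d\ell_{j+1})$. In particular it reproduces affine functions. By Parseval's identity and Cauchy–Schwarz, this kernel satisfies
$$\|P_j\|_{\ell^2}\le C\ell_{j+1}^{-d/2},\qquad\|\nabla P_j\|_{\ell^2}\le C\ell_{j+1}^{-d/2-1},\qquad\|P_j\|_{\ell^1}\le C.\tag{3.2}$$

Under $\mathbb P$, let $\zeta_0,\dots,\zeta_{N-1},\varphi_N$ be independent. Each $\zeta_j$ is centered Gaussian with covariance $\Gamma_j$. The field $\varphi_N$ is a centered Gaussian field of covariance $G_N$ plus an independent uniform constant in $[0,\sqrt\beta)$. Define
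$$\varphi_j=P_j\varphi_{j+1}+\zeta_j.$$
Since $G_j=P_j^2G_{j+1}+\Gamma_j$, the non-zero modes of $\varphi_j$ have covariance $G_j$. Its zero mode is independent of them and uniform modulo $\sqrt\beta$.

At scale $j$, we write $X^+$ for the $10d\ell_{j+1}$-neighborhood of $X$.

**Lemma 3.1.** *Let $0\le\kappa\le\frac18$ and $X\subset\mathbb T$. For real fields $\varphi,\psi$,*
$$\mathbb Ee^{\frac\kappa2\|\nabla(P_j\varphi+\zeta_j)\|_X^2}\le e^{C|X|\ell_j^{-d}}e^{\frac\kappa2\|\nabla\varphi\|_{X^+}^2},\tag{3.3}$$
$$\mathbb Ee^{\frac\kappa2\|\nabla(\psi+\zeta_j)\|_X^2}\le e^{C|X|\ell_j^{-d}}e^{\kappa\|\nabla\psi\|_X^2},\qquad\mathbb Ee^{\frac\kappa2\|\nabla\varphi_j\|_X^2}\le e^{C|X|\ell_j^{-d}}.\tag{3.4}$$

*Proof.* Let $\Pi$ denote restriction to the edges of $X$, and let $\Sigma=\Pi\nabla\Gamma_j\nabla^*\Pi^*$. For every vector $v$,
$$\mathbb Ee^{\frac\kappa2|v+\Pi\nabla\zeta_j|^2}=\det(1-\kappa\Sigma)^{-1/2}\,e^{\frac\kappa2\langle v,(1-\kappa\Sigma)^{-1}v\rangle}.$$
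Let $P_j$ act componentwise on functions of edges, and put $M=\Pi P_j$. Since $\nabla\Gamma_j\nabla^*\le\Delta\Gamma_j\le4(1-P_j^2)$, we have
$$1-\kappa\Sigma\ge\tfrac12(1+MM^*)\ge\tfrac12.$$
The determinant factor is thus at most $e^{\kappa\,\mathrm{tr}\,\Sigma}$, and $\mathrm{tr}\,\Sigma\le C|X|\ell_j^{-d}$ by (3.1). This gives the first bound in (3.4).

For (3.3), take $v=Mv'$, where $v'$ is $\nabla\varphi$ restricted to the edges of $X^+$. As $M$ is a contraction, $2M^*(1+MM^*)^{-1}M\le1$, which proves the bound. The last estimate follows from the same determinant formula and $\Delta G_j\le2T_j^2$. ∎

### 3.2. Activities

Put
$$\delta_j=\tfrac1{100}(j+1)^{-3/2},\qquad\kappa_j=\tfrac1{32}+\sum_{i<j}\delta_i\le\tfrac1{16},\qquad\rho_j=1-\sum_{i<j}\delta_i\ge\tfrac12.$$
A *polymer* is a non-empty set $X\subset\mathbb T$. Its *size* $|X|_j$ is the least number of balls of radius $\ell_j$ which cover $X$ and have a connected intersection graph. Size is subadditive for intersecting sets. Moreover,
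$$|X^+|_{j+1}\le C(1+|X|_j/L).\tag{3.5}$$
To see this, walk around a spanning tree of an optimal cover, keep every $L$-th center, and surround each retained center by $C$ balls of radius $\ell_{j+1}$.

Let $\Omega_j(X)$ be the convex open set of $\varphi\in\mathbb C^X$ with $|\mathrm{Im}\,\varphi|<\rho_j$ on $X$ and $|\nabla\mathrm{Im}\,\varphi|<\ell_j^{-d/2}$ on each edge of $X$.

**Definition 3.2.** An *activity at scale $j$* assigns to each polymer a holomorphic function $K(X,\cdot)$ on $\Omega_j(X)$, real on real fields, such that
$$K(X,\varphi+\sqrt\beta)=K(X,\varphi),\qquad K(X+z,\varphi)=K(X,\theta_z\varphi+\sqrt\beta\,\bar s\cdot z).\tag{3.6}$$
With $A=A(d)$ to be fixed in Section 4, we set
$$\|K(X)\|_j=\sup_{\varphi\in\Omega_j(X)}|K(X,\varphi)|e^{-\frac{\kappa_j}2\|\nabla\mathrm{Re}\,\varphi\|_X^2},\qquad\|K\|_j=\frac1{\nu_j}\sum_XA^{|X|_j}\|K(X)\|_j.$$
Its partition function is $Z(K,\varphi)=\sum\prod_iK(X_i,\varphi)$, where the sum is over all sets of pairwise disjoint polymers.

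An activity $Q$ is *quadratic with coefficient* $\mathsf b$, a real symmetric matrix, if two conditions hold. First, it is supported on the translates of one ball of radius at most $20d\ell_j$. Second, on such a ball it is a quadratic form in $\nabla\varphi$ which equals $\frac12y\cdot\mathsf by$ on affine functions of gradient $y$.

### 3.3. Summing over clusters

Consider a finite set of *objects* on which the translations of $\mathbb T$ act. Each object $o$ has a polymer $H_o$, called its *host*, which moves with it. It also has a translation-invariant weight $\omega_o\ge0$. A *cluster* $\mathcal C$ is a non-empty set of objects whose hosts have a connected intersection graph. We write $H_{\mathcal C}$ for the union of these hosts.

Partition $\mathbb T$ into cubic cells of side $\ell_j$, and assign each object to some cell meeting its host. Put $\mathcal C!=\prod_\square n_\square!$, where $n_\square$ counts the objects of $\mathcal C$ assigned to the cell $\square$.

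**Lemma 3.3.** *There is $A_1=A_1(d,A)\ge A$ such that, if $W:=\nu_j^{-1}\sum_o\omega_oA_1^{|H_o|_j}\le\frac12$, then*
$$\frac1{\nu_j}\sum_{|\mathcal C|\ge2}\mathcal C!\,A^{|H_{\mathcal C}|_j}\prod_{o\in\mathcal C}\omega_o\le4W^2.$$

*Proof.* There are at most $\nu_jC_1^m$ connected sets of $m$ cells. Put
$$A_2=A(4C_1)^{3^d},\qquad A_1=2\cdot3^dA_2,\qquad\tilde\omega_o=\omega_oA_2^{|H_o|_j}/(2W).$$
At most $m(3\ell_j)^d$ translations make a polymer of size $m$ meet a given cell. By translation invariance, the $\tilde\omega_o$ assigned to any one cell therefore sum to at most $\frac12$.

Given a cluster, choose optimal covers of its hosts, and let $U$ be the set of cells they meet. Then $U$ is connected and $|U|\le3^d\sum_{o\in\mathcal C}|H_o|_j$. Hence the term of $\mathcal C$ is at most
$$4W^2(4C_1)^{-|U|}\,\mathcal C!\prod_{o\in\mathcal C}\tilde\omega_o.$$
The sum of $\mathcal C!\prod\tilde\omega_o$ over all sets of objects assigned to cells of $U$ is at most $(\sum_{p\ge0}2^{-p})^{|U|}=2^{|U|}$. Summing over $U$ finishes the proof. ∎

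**Lemma 3.4.** *If $|b|,\eta\le c$, then $Z_0=Z(Q_0+R_0,\cdot)$, where $Q_0$ is quadratic with coefficient $b$ and*
$$\|Q_0\|_0\le C|b|,\qquad\|R_0\|_0\le C(\eta^2+|b|^2).$$

*Proof.* Expand both products in (2.1). Regard each $w_x$ and $w'_x$ as an object with host $B(x,1)$. Since $\mathbf E_\varphi$ is a product measure, every term factorizes over clusters. Let $K_0(Y)$ be the sum of the contributions of clusters with $H_{\mathcal C}=Y$. It satisfies (3.6), and $Z_0=Z(K_0,\cdot)$.

Put $Q_0(B(x,1),\varphi)=\frac12\nabla\varphi(x)\cdot b\nabla\varphi(x)$ and $g_x=\exp(\frac{\kappa_0}4|\nabla\mathrm{Re}\,\varphi(x)|^2)$. On $\Omega_0$ we have
$$|Q_0(B(x,1))|\le C|b|g_x,\qquad|w'_x-Q_0(B(x,1))|\le C(\eta^2+|b|^2)g_x.$$
Writing $\xi=u-\mathrm{Re}\,\varphi$, assumption (HT) gives $|w_x|\le C\varepsilon g_xe^{|\nabla\xi(x)|^2/250}$. Each one-site factor of $\mathbf E_\varphi$ extends holomorphically, with weights bounded in modulus by $C\sqrt\beta e^{-4d\xi_x^2}$. Therefore, for every set $I$ of sites,
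$$\Big|\mathbf E_\varphi\prod_{x\in I}w_x\Big|\le\prod_{x\in I}C\varepsilon g_x.$$
The one-object clusters thus give $Q_0$ up to an error of norm $C(\eta^2+|b|^2)$. By Lemma 3.3, the remaining clusters have total norm at most $C(|b|+\eta^2)^2$. ∎

## 4. The renormalization step

**Proposition 4.1.** *One can choose $A$, $L$ and $C_0\ge1$ depending only on $d$, and an integer $j_0\le C_0\log(1/\gamma)$, so that the following holds.*

*Let $j<N$. Let $K=Q+R$ be an activity at scale $j$, with $Q$ quadratic of coefficient $\mathsf b$, and suppose that $\mathsf k:=\|Q\|_j+\|R\|_j\le\delta_j^{1/2}/C_0$. Then there are $\mathcal E\in\mathbb R$ and an activity $K'=Q'+R'$ at scale $j+1$, with $Q'$ quadratic of coefficient $\mathsf b'$, such that for real $\varphi$,*
$$\mathbb E\,Z(K,P_j\varphi+\zeta_j)=e^{\mathcal E}Z(K',\varphi),\qquad|\mathcal E|\le\nu_j\mathsf k.\tag{4.1}$$
*Moreover,*
$$|\mathsf b'-\mathsf b|\le C_0\|R\|_j,\qquad\|Q'\|_{j+1}\le C_0|\mathsf b'|+\tfrac18\mathsf k,\qquad\|R'\|_{j+1}\le\lambda_j\|R\|_j+C_0\delta_j^{-1}\mathsf k^2,\tag{4.2}$$
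*where $\lambda_j=C_0$ for $j<j_0$ and $\lambda_j=\frac18$ for $j\ge j_0$.*

The proof occupies this section. We abbreviate $\ell=\ell_j$, $\ell'=\ell_{j+1}$, $\delta=\delta_j$, $P=P_j$, $\zeta=\zeta_j$ and $m=|X|_j$. Constants $C$ do not depend on $L$, while $C_L$ may. In factors $C^m$, the constant does not depend on $A$ either. We take $A$ to be four times the largest such constant, and then take $L$ large.

### 4.1. Local estimates

Call $X$ *small* if $m\le L$, and *large* otherwise. A small polymer lifts to $\mathbb Z^d$, and we let $x_X$ be its lexicographically first point. Then $X\subset B(x_X,2m\ell)$, and translation covariance gives
$$\sum_{X\text{ small},\ x_X=0}A^m\|K(X)\|_j\le\ell^{-d}\|K\|_j.\tag{4.3}$$
For large $L$, the activity $Q$ is supported on small polymers.

Define the integrated activity and its harmonics by
$$F(X,\psi)=\mathbb EK(X,\psi+\zeta),\qquad F^q(X,\psi)=\int_0^1F(X,\psi+\sqrt\beta t)e^{-2\pi iqt}dt.$$
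By (3.4) and (3.6),
$$|F(X,\psi)|\le C^m\|K(X)\|_je^{\kappa_j\|\nabla\mathrm{Re}\,\psi\|_X^2},\qquad F^q(X+x,\psi)=e^{2\pi iq\bar s\cdot x}F^q(X,\theta_x\psi).\tag{4.4}$$

Call $\psi$ *interior* if $|\mathrm{Im}\,\psi|\le\rho_j-\delta/2$ on $X$ and $|\nabla\mathrm{Im}\,\psi|\le\frac12\ell^{-d/2}$ on its edges. For $v\in\mathbb C^X$ put
$$[v]=\max\big\{\delta^{-1}\max|v|,\ \ell^{d/2}\max|\nabla v|\big\}.$$
For interior $\psi$ and $0\le p\le3$, the field derivatives satisfy
$$|\partial^pF^q(X,\psi)(v_1,\dots,v_p)|\le C^m\|K(X)\|_j\,e^{-\delta|q|}\,e^{\|\nabla\psi\|_X^2}\prod_{i=1}^p[v_i].\tag{4.5}$$
Indeed, by periodicity we may shift $\sqrt\beta t$ by $\pm i\delta/4$, which produces the factor $e^{-\delta|q|}$ since $\beta\le1$. Then apply Cauchy's estimate on the polydisc of radii $1/(16[v_i])$. On this polydisc the field stays in $\Omega_j(X)$, and its squared gradient norm is at most $2\|\nabla\psi\|_X^2+Cm$.

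Now let $H_z=B(z,20d\ell')$ and $\varphi\in\Omega_{j+1}(H_z)$. Put
$$\psi=P\varphi,\qquad t=t_z=1+\|\nabla\mathrm{Re}\,\varphi\|_{H_z}.$$
Since $\|\nabla\mathrm{Im}\,\varphi\|_{H_z}\le C$, the bounds (3.2) give, on $B(z,4\ell')$,
$$|\nabla\psi|\le Ct\ell'^{-d/2},\qquad|\nabla\nabla\psi|\le Ct\ell'^{-d/2-1},\tag{4.6}$$
$$|\nabla\mathrm{Im}\,\psi|\le C\ell'^{-d/2},\qquad|\mathrm{Im}\,\psi|\le\rho_{j+1}+C\ell'^{1-d/2}.\tag{4.7}$$
The bounds (4.7) at a point $x$ use $\varphi$ only on $B(x,3d\ell')$.

Because $d\ge3$, we have $\ell^{1-d/2}\le C\delta$, and $C\ell'^{1-d/2}\le\delta/2$ for large $L$. So $\psi$ is interior on every small $X$ with $x_X\in B(z,\ell')$. For such $X$ we also have
$$\|\nabla\psi\|_X^2\le CL^{1-d}t^2\le t^2/1000.$$
Finally, $t^3e^{t^2/1000}\le Ce^{\kappa_{j+1}(t-1)^2/2}$. Thus factors up to $t^3e^{\|\nabla\psi\|_X^2}$ cost only a constant in the norm at scale $j+1$.

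### 4.2. The first-order term

Write $\mathrm{Av}_z$ for $|B(z,\ell')|^{-1}$ times the sum over small $X$ with $x_X\in B(z,\ell')$. Define
$$J_z=\mathrm{Av}_z\big[F^0(X,0)+\partial F^0(X,0)\psi\big],\qquad Q'(H_z,\varphi)=\mathrm{Av}_z\,\tfrac12\partial^2F^0(X,0)(\psi,\psi),$$
$$R^{(1)}(H_z,\varphi)=\mathrm{Av}_zF(X,\psi)-J_z-Q'(H_z,\varphi).$$
These expressions are linear in $K$. The term $R^{(1)}$ vanishes when $K=Q$, because then $F-Q$ is constant. In estimating $R^{(1)}$ we may therefore take $K=R$.

By (4.3), a bound $\tau C^m\|K(X)\|_jt^3e^{t^2/1000}$ on the summands of $\mathrm{Av}_z$ yields the bound $CL^d\tau\|K\|_j$ on the norm at scale $j+1$. We use this repeatedly.

*Constant and linear terms.* The linear functional $\psi\mapsto\sum_{X\text{ small}}\partial F^0(X,0)\psi$ on $\mathbb C^{\mathbb T}$ is translation invariant and vanishes on constants. It is therefore zero. Hence
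$$\sum_zJ_z=\mathcal E:=\sum_{X\text{ small}}F^0(X,0),\qquad|\mathcal E|\le\nu_j\mathsf k.\tag{4.8}$$

*The zeroth harmonic.* Let $v=\psi-\psi(x_X)$, and let $v'(x)=v(x)-\nabla\psi(x_X)\cdot(x-x_X)$. By (4.6),
$$[v]\le CmtL^{-d/2},\qquad[v']\le Cm^2tL^{-d/2-1}.$$
By (4.7), the segment from $0$ to $v$ consists of interior fields. The function $F^0$ is invariant under adding real constants, hence complex ones within its convex domain. So $F^0(X,\psi)=F^0(X,v)$.

Applying (4.5) with $p\le1$ gives
$$|J_z|\le C\ell^{-d}\mathsf k\,t_z.\tag{4.9}$$
Applying it with $p=3$ bounds the third-order Taylor remainder with $\tau=L^{-3d/2}$. The zeroth harmonic thus contributes at most $CL^{-d/2}\|R\|_j$ to $\|R^{(1)}\|_{j+1}$.

*The quadratic term.* Define the symmetric matrix $\mathsf b'$ by
$$y\cdot\mathsf b'y=\sum_{X\text{ small},\ x_X=0}\partial^2F^0(X,0)(l_y,l_y),\qquad l_y(x)=y\cdot x.$$
Since $P$ reproduces affine functions, $Q'$ is quadratic with coefficient $\mathsf b'$. The contribution of $Q$ to $\mathsf b'$ is exactly $\mathsf b$. As $[l_y]\le Cm|y|\ell^{d/2}$, the bounds (4.3) and (4.5) give $|\mathsf b'-\mathsf b|\le C\|R\|_j$.

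In $Q'$, replace $\psi$ by its affine approximation $v-v'$. The error is bounded with $\tau=L^{-d-1}$. What remains is the average of $\frac12\nabla\psi\cdot\mathsf b'\nabla\psi$ over $B(z,\ell')$. By (4.6),
$$\|Q'\|_{j+1}\le C|\mathsf b'|+CL^{-1}\mathsf k.$$
This proves the first two bounds in (4.2).

*The non-zero harmonics.* For every $j$, the first bound in (4.4) shows that $F-F^0$ contributes at most $CL^d\|R\|_j$. We now improve this for large $j$.

Suppose that $\ell'^{1/4}\ge2/\gamma$, and put $q_j=(\frac14\log\ell')^2$. Since $|\bar s-s|_\infty\le1/\ell'$, condition (NR) gives
$$\|q\bar s\|\ge\gamma\ell'^{-1/4}-q_j/\ell'\ge\ell'^{-1/2}\qquad\text{for }1\le|q|\le q_j.$$
Fix such a $q$, a coordinate $i$ with $\mathrm{dist}(q\bar s_i,\mathbb Z)\ge\ell'^{-1/2}$, and a small $X$ with $x_X=0$. By (4.4), the translates of $X$ contribute
$$\frac1{|B(z,\ell')|}\sum_{x\in B(z,\ell')}e^{2\pi iq\bar s\cdot x}g(x),\qquad g(x)=F^q(X,\theta_x\psi).\tag{4.10}$$
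From (4.6) we get $[\theta_x\nabla_i\psi]\le Ct/\ell'$. The segment from $\theta_x\psi$ to $\theta_{x+e_i}\psi$ consists of interior fields, so (4.5) yields
$$|g|+\ell'|\nabla_ig|\le C^m\|R(X)\|_j\,e^{-\delta|q|}\,te^{t^2/1000}.$$
The partial sums of $e^{2\pi iq\bar s\cdot x}$ along a line in direction $e_i$ are bounded by $\ell'^{1/2}$. Summing by parts on each such line bounds (4.10) by $C\ell'^{-1/2}$ times the right side of the last display.

For $|q|>q_j$ we use only the bound on $|g|$. Altogether the non-zero harmonics contribute at most
$$CL^d\,\delta_j^{-1}\big(\ell_{j+1}^{-1/2}+e^{-\delta_jq_j}\big)\|R\|_j.$$
The coefficient tends to zero as $j\to\infty$, since $\delta_jq_j\ge c\sqrt{j+1}$. Taking $L$ large, we conclude that for some $j_0\le C_L\log(1/\gamma)$,
$$\|R^{(1)}\|_{j+1}\le C_L\|R\|_j\ \text{ for all }j,\qquad\|R^{(1)}\|_{j+1}\le\tfrac1{16}\|R\|_j\ \text{ for }j\ge j_0.\tag{4.11}$$

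### 4.3. Concluding the proof

By (4.8),
$$e^{-\mathcal E}\,\mathbb EZ(K,P\varphi+\zeta)=\mathbb E\Big[Z(K,P\varphi+\zeta)\prod_z\big(1+(e^{-J_z}-1)\big)\Big].$$
We expand the right side using three kinds of objects.

1. A pair $(X,z)$, with $X$ small and $x_X\in B(z,\ell')$, has host $H_z$ and value $|B(z,\ell')|^{-1}K(X,P\varphi+\zeta)$.
2. A large polymer $X$ has host $X^+$ and value $K(X,P\varphi+\zeta)$.
3. A site $z$ has host $H_z$ and value $e^{-J_z}-1$.

Call a set of objects *admissible* if the polymers of its objects of the first two kinds are pairwise disjoint. The right side is then the sum, over admissible sets, of the expected product of the values.

The host of an object with polymer $X$ contains $X^+$. Polymers in different clusters are therefore disjoint and farther apart than the range of $\Gamma_j$. So the expectation factorizes over clusters, and (4.1) holds with
$$K'(Y,\varphi)=\sum_{\mathcal C\text{ admissible cluster},\ H_{\mathcal C}=Y}\mathbb E\prod_{o\in\mathcal C}\mathrm{value}(o).$$
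By (4.7) and (3.3), this is holomorphic on $\Omega_{j+1}(Y)$. It satisfies (3.6) by construction. Put $R'=K'-Q'$.

Consider one admissible cluster. Its polymers are disjoint, so we can apply (3.3) to their union. The objects of the first two kinds then contribute at most
$$e^{\frac{\kappa_j}2\|\nabla\mathrm{Re}\,\varphi\|_Y^2}\prod\omega_o,$$
where $\omega_o=|B(z,\ell')|^{-1}C^m\|K(X)\|_j$ for the first kind and $\omega_o=C^m\|K(X)\|_j$ for the second.

Assign each object $z$ of the third kind to the cell of side $\ell'$ containing $z$. Suppose a cell $\square$ receives $p\ge1$ such objects, and let $t_\square$ be the largest of their $t_z$. By (4.9) and the assumption on $\mathsf k$, the sum of their $|J_z|$ is at most $\sqrt\delta\,t_\square$. Using $|e^{-J}-1|\le|J|e^{|J|}$ and $t^p\le p!\,\delta^{-p/2}e^{\sqrt\delta t}$, the product of their values is at most
$$p!\,(C\delta^{-1/2}\ell^{-d}\mathsf k)^p\,e^{2\sqrt\delta\,t_\square}.$$
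Now $\sum_\square(t_\square-1)^2\le C_2\|\nabla\mathrm{Re}\,\varphi\|_Y^2$ for some $C_2(d)$, and $2\sqrt\delta\,t_\square\le C+\frac\delta{2C_2}(t_\square-1)^2$. Give these objects the weight $\omega_o=C\delta^{-1/2}\ell^{-d}\mathsf k$. Since $\kappa_{j+1}=\kappa_j+\delta$, we obtain
$$\Big|\mathbb E\prod_{o\in\mathcal C}\mathrm{value}(o)\Big|\le\mathcal C!\,e^{\frac{\kappa_{j+1}}2\|\nabla\mathrm{Re}\,\varphi\|_Y^2}\prod_{o\in\mathcal C}\omega_o.$$

We apply Lemma 3.3 at scale $j+1$. For large $X$, (3.5) gives $C^mA_1^{|X^+|_{j+1}}\le(A/2)^m$ once $L$ is large. The objects of the second kind therefore contribute at most $L^d2^{-L}\|R\|_j\le\frac1{16}\|R\|_j$ to $W$. All other hosts have bounded size, so $W\le C_L\delta^{-1/2}\mathsf k\le\frac12$. Clusters with at least two objects thus have total norm at most $C_L\delta^{-1}\mathsf k^2$.

It remains to treat one-object clusters. Those of the second kind have norm at most $\frac1{16}\|R\|_j$, by the bound just given. Those of the first and third kinds with host $H_z$ add up to
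$$Q'(H_z)+R^{(1)}(H_z)+(e^{-J_z}-1+J_z).$$
The last term has norm at most $C_L\mathsf k^2$ by (4.9). Together with (4.11), this proves the third bound in (4.2), and Proposition 4.1. ∎

From now on $L$ is fixed, and all constants depend only on $d$.

## 5. Comparison with a Gaussian field

### 5.1. Choosing the stiffness

Put $\epsilon_j=2^{-j}\eta$. Starting from Lemma 3.4, let $K_j=Q_j+R_j$ be the activities produced by Proposition 4.1. Let $b_j$ be the coefficient of $Q_j$, so that $b_0=b$. We enlarge $C_0$ to exceed the constants in Lemma 3.4.

**Proposition 5.1.** *If $C_*$ is large enough, there is a matrix $b$ with $|b|\le\eta$ such that $K_j$ is defined and $\|Q_j\|_j+\|R_j\|_j\le\epsilon_j$ for all $j\le N$.*

*Proof.* Let $\mathcal B_j$ be the set of $b$ for which $K_0,\dots,K_j$ are defined and $|b_i|\le\epsilon_i/(4C_0)$ for all $i\le j$. We claim that on $\mathcal B_j$,
$$\|Q_j\|_j\le\epsilon_j/2,\qquad\|R_j\|_j\le\epsilon_j/(8C_0^2).\tag{5.1}$$
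For small $\eta$, these bounds allow the next step to be performed when $j<N$.

The case $j=0$ is Lemma 3.4. Suppose (5.1) holds up to $j$. On $\mathcal B_{j+1}$, (4.2) gives $\|Q_{j+1}\|_{j+1}\le\epsilon_{j+1}/4+\epsilon_j/8=\epsilon_{j+1}/2$. The numbers $r_i=2^i\|R_i\|_i$ satisfy $r_0\le C\eta^2$ and $r_{i+1}\le2\lambda_ir_i+C\eta^2$ for $i\le j$. Therefore
$$r_{j+1}\le C(2C_0)^{j_0}\eta^2\le\gamma^{-C}\eta^2.$$
By (1.1), this is at most $\eta/(8C_0^2)$ when $C_*$ is large. The claim follows.

Each $K_{j+1}(X,\varphi)$ is jointly continuous in $\varphi$ and $b\in\mathcal B_j$. Indeed, it is built from finite sums and Gaussian integrals whose covariances are continuous in $b$, and the integrands are locally bounded in $L^2$ by Lemma 3.1. By Cauchy's formula, field derivatives are continuous as well. Hence $b_{j+1}$ is continuous on $\mathcal B_j$, and inductively each $\mathcal B_j$ is closed.

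By (4.2) and (5.1), $|b_{j+1}-b_j|\le\epsilon_j/(8C_0)$ on $\mathcal B_j$. Extend $b_{j+1}-b_j$ to a continuous function $\Theta_j$ on the ball $\mathcal B_0$, with the same bound. The map $-\sum_{j<N}\Theta_j$ sends $\mathcal B_0$ into itself, so it has a fixed point $b$ by Brouwer's theorem. For this $b$, induction on $j$ shows that $b_j=-\sum_{i=j}^{N-1}\Theta_i(b)$ and $b\in\mathcal B_j$. ∎

### 5.2. The coupling

Fix $b$ as in Proposition 5.1. In the next statement, fields are considered modulo constants.

**Proposition 5.2.** *For each $j\le N$, the field $u$ can be coupled with centered stationary Gaussian fields $\xi_j$ and $\psi_j$ as follows. The field $\xi_j$ is independent of $u$ and has covariance operator at most $C\ell_j^2$. The field $\psi_j$ has covariance $G_j$. Finally,*
$$\mathbb E\big\|\nabla(ST_j^3u+\xi_j-\psi_j)\big\|_2^2\le C\epsilon_j\nu_j.\tag{5.2}$$

*Proof.* Write $Z_j=Z(K_j,\varphi_j)$. By Minkowski's inequality and (3.4) with $\kappa=2\kappa_j$,
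$$\|Z_j-1\|_{L^2(\mathbb P)}\le\prod_X\big(1+A^{|X|_j}\|K_j(X)\|_j\big)-1\le e^{\epsilon_j\nu_j}-1.$$
Since $\nu_N\le C$ and $\eta$ is small, this gives $\mathbb EZ_N\ge e^{-C\epsilon_N\nu_N}$. Iterating (4.1) then gives $\mathbb EZ_j\ge e^{-C\epsilon_j\nu_j}$ for all $j$.

Let $\mathbb Q$ have density $Z_0/\mathbb EZ_0$ with respect to $\mathbb P$. By (4.1), the law of $\varphi_j$ under $\mathbb Q$ has density $Z_j/\mathbb EZ_j$ with respect to its law under $\mathbb P$. By Jensen's inequality, its relative entropy is at most
$$\log\frac{\mathbb EZ_j^2}{(\mathbb EZ_j)^2}\le C\epsilon_j\nu_j.$$
Talagrand's inequality [15] states that a law with relative entropy $\mathcal H$ with respect to a standard Gaussian vector can be coupled to it with mean squared distance at most $2\mathcal H$. Under $\mathbb P$, the vector $\nabla\varphi_j$ is Gaussian with covariance at most $2$. So $\varphi_j$, sampled from $\mathbb Q$, can be coupled with $\psi_j$ so that $\mathbb E\|\nabla(\varphi_j-\psi_j)\|_2^2\le C\epsilon_j\nu_j$.

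Under $\mathbb Q$, the field $\varphi_0$ has the law of the field $\varphi$ of Section 2.3. We may thus realize it as $Su$ plus independent Gaussian noise of covariance $\sigma^2S$. The density of $\mathbb Q$ depends only on $\varphi_0$, so the conditional law of $\varphi_j$ given $\varphi_0$ is the same under $\mathbb Q$ and $\mathbb P$. On non-zero modes, this law is Gaussian with mean $T_jG_jG_0^{-1}\varphi_0=T_j^3\varphi_0$ and covariance $G_j(1-T_j^4)$. The latter is at most $C\ell_j^2$ by (3.1). Hence $\varphi_j=ST_j^3u+\xi_j$, with $\xi_j$ as stated. ∎

## 6. Proofs of the main theorems

**Proof of Theorem 1.1.** By (3.1), $\mathbb E\|\nabla\psi_j\|_2^2\le C\nu_j$. Since $\xi_j$ is centered and independent of $u$, (5.2) gives $\mathbb E\|\nabla ST_j^3u\|_2^2\le C\nu_j$. In terms of $\varrho_n(k)=n^{-2d}\,\mathbb E|\sum_xu_xe^{-ik\cdot x}|^2$, this implies
$$\sum_{k\ne0}\Delta(k)T_j(k)^6\varrho_n(k)\le C\ell_j^{-d}.$$
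For $k\ne0$, let $j\le N$ be the largest index with $T_j(k)\ge\frac12$. Then $\Delta(k)\ge c\ell_j^{-2}$. This follows from (3.1) if $j<N$, and from $n\le C\ell_N$ if $j=N$. Grouping the modes by this index,
$$\sum_{k\ne0}\varrho_n(k)\le C\sum_j\ell_j^{2-d}\le C.$$
By translation invariance,
$$\mathbb E(u_x-u_0)^2\le C\qquad\text{uniformly in }x\text{ and }n.\tag{6.1}$$

By Theorem 2.1 and Fatou's lemma, the variables $\Phi_x=\phi_x-\phi_0-s\cdot x$ satisfy $\mathbb E\Phi_x^2\le C/\beta$ under $\mu_s^\nabla$. Let $\tilde\phi_0$ be a weak $L^2$ limit point, as $M\to\infty$, of the averages of $-\Phi_y$ over $y\in B(0,M)$. Put $\tilde\phi_x=\tilde\phi_0\circ\theta_x$. Then $\mathbb E\tilde\phi_0=0$ and $\mathbb E\tilde\phi_0^2\le C/\beta$. The identity $\Phi_y\circ\theta_x=\Phi_{x+y}-\Phi_x$ gives $\tilde\phi_x-\tilde\phi_0=\Phi_x$.

By the ergodic theorem, the averages of $\phi_x-s\cdot x$ over $B(0,M)$ converge almost surely to $h=\phi_0-\tilde\phi_0$. Fix the additive integer constant in $\phi$ by requiring $h\in[0,1)$. This normalization is determined by the configuration outside any finite set, so the resulting law $\mu_s$ satisfies the DLR equations. Translation by $y$ rotates $h$ by $s\cdot y$ modulo $1$. Since $s\notin\mathbb Q^d$, the law of $h$ is uniform. ∎

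**Proof of Corollary 1.2.** Let $\mathcal N$ consist of the slopes which fail (NR) for every $\gamma$. Each of them satisfies $\|qs\|<e^{-\sqrt q}$ for infinitely many $q$. Within a unit cube, the solutions for a given $q$ are covered by $Cq^d$ cubes of side $2e^{-\sqrt q}$. Hence $\mathcal N$ has Hausdorff dimension zero.

For fixed $\gamma$, the slopes in $[0,1]^d$ failing (NR) have measure at most $\sum_q(2\gamma e^{-\sqrt q})^d\le C\gamma^d$. Taking $\gamma=e^{-1/(C_*\beta)}$ gives the second assertion. ∎

**Proof of Theorem 1.3.** First suppose that $\hat f$ is supported in a compact subset of $\mathbb R^d\setminus\{0\}$. For large $r$, the periodization of $f_r$ on $\mathbb T$ has Fourier transform $r^{(d-2)/2}\hat f(rk)$. Let $j$ be the largest index with $\ell_j\le r/\log r$, and take $n$ so large that $j\le N$. As $r\to\infty$,
$$\ell_j/r\to0,\qquad\epsilon_j(r/\ell_j)^d\to0.$$
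By (3.1), $S$ and $T_j$ tend to $1$ uniformly on the Fourier support of $f_r$. Put $f'=(ST_j^3)^{-1}f_r$. In the coupling of Proposition 5.2,
$$\langle f_r,u\rangle=\langle f',\psi_j\rangle-\langle f',\xi_j\rangle+\langle f',ST_j^3u+\xi_j-\psi_j\rangle.$$
Replace $f_r$ by an independent uniformly random translate. This changes neither the law of the left side nor that of the first term on the right. The second term has second moment $O(\ell_j^2/r^2)$. By Parseval's identity and (5.2), the third has second moment at most
$$C\epsilon_j\ell_j^{-d}\max_{k\neq0}\frac{|\hat f'(k)|^2}{\Delta(k)}=O\big(\epsilon_j(r/\ell_j)^d\big).$$
Thus, in the quadratic Wasserstein distance,
$$W_2\big(\langle f_r,u\rangle,\ N(0,\langle f',G_jf'\rangle)\big)=o(1)\qquad\text{as }r\to\infty,\tag{6.2}$$
uniformly in large $n$.

Let $n\to\infty$ along a subsequence on which $b$ converges, and put $a=I+\lim b$. By Theorem 2.1 and (6.1), $\langle f_r,u\rangle$ converges in law to $\sqrt\beta\sum_xf_r(x)\tilde\phi_x$. The bound (6.2) passes to the limit by lower semicontinuity of $W_2$. The limiting symbol satisfies $D(k)=k\cdot ak+O(|k|^3)$, and the theorem follows for this class of $f$.

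Let $\varrho$ be the spectral measure of $\tilde\phi$. It is finite, and it has no atom at zero by ergodicity. The convergence of variances just proved bounds its mass on dyadic annuli, and gives $\varrho(\{|k|\le t\})=O(t^{d-2})$. By Poisson summation, every Schwartz function $f$ then satisfies
$$\limsup_{r\to\infty}\mathrm{Var}\Big(\sum_xf_r(x)\tilde\phi_x\Big)\le C'\sum_{i\in\mathbb Z}2^{i(d-2)}\sup_{2^i\le|k|\le2^{i+1}}|\hat f(k)|^2,$$
with $C'$ independent of $f$. Apply this to the difference between $f$ and a smooth truncation of it to a large annulus in Fourier space. The right side can be made arbitrarily small, which proves the general case. ∎

**Proof of Theorem 1.4.** Fix $f\ne0$ with $\hat f$ compactly supported away from zero, and let $Y_r=\sum_xf_r(x)\tilde\phi_x$. The proof of (6.2) applies to the difference of $f_r$ and any translate of it, with at most twice the error. By the Riemann–Lebesgue lemma, the corresponding Gaussian variance tends to twice the original one as the translation tends to infinity. So there is $c'>0$ such that, for all large $r$,
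$$\liminf_{|y|\to\infty}\|Y_r-Y_r\circ\theta_y\|_{L^2}\ge c'.\tag{6.3}$$

Suppose that $\chi<\infty$, and put $\bar Y_r=\mathbb E[Y_r\mid h]$. The $\sigma$-algebra generated by $h$ is translation invariant, so
$$\|Y_r-\bar Y_r\|_{L^2}^2\le\chi\sum_xf_r(x)^2=O(r^{-2}).$$
Choose a sequence $|y|\to\infty$ along which $s\cdot y\to0$ modulo $1$. Since $\bar Y_r$ is a square-integrable function of the uniform variable $h$, we have $\|\bar Y_r-\bar Y_r\circ\theta_y\|_{L^2}\to0$ along this sequence. The left side of (6.3) is therefore $O(1/r)$, a contradiction. ∎

## References

1. S. Adams, R. Kotecký and S. Müller, *Strict convexity of the surface tension for non-convex potentials*, arXiv:1606.09541.
2. A. Adhikari, R. Gheissari and R. Peled, *On the rigidity of sloped height functions in $d\ge3$ and non-crossing surfaces*, arXiv:2609.01499.
3. M. Peyrard and S. Aubry, *Critical behaviour at the transition by breaking of analyticity in the discrete Frenkel–Kontorova model*, J. Phys. C 16 (1983).
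4. R. Bauerschmidt, *A simple method for finite range decomposition of quadratic forms and Gaussian fields*, Probab. Theory Related Fields 157 (2013).
5. R. Bauerschmidt, J. Park and P.-F. Rodriguez, *The Discrete Gaussian model, I. Renormalisation group flow at high temperature*, Ann. Probab. 52 (2024).
6. G. Benfatto, G. Gentile and V. Mastropietro, *Electrons in a lattice with an incommensurate potential*, J. Stat. Phys. 89 (1997).
7. D. Brydges, G. Guadagni and P. K. Mitter, *Finite range decomposition of Gaussian processes*, J. Stat. Phys. 115 (2004).
8. D. Brydges and H.-T. Yau, *Grad $\phi$ perturbations of massless Gaussian fields*, Comm. Math. Phys. 129 (1990).
9. D. van Engelenburg and M. Lis, *On the duality between height functions and continuous spin models*, preprint (2023).
10. E. Fradkin, D. A. Huse, R. Moessner, V. Oganesyan and S. L. Sondhi, *Bipartite Rokhsar–Kivelson points and Cantor deconfinement*, Phys. Rev. B 69 (2004).
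11. M. Göpfert and G. Mack, *Proof of confinement of static quarks in 3-dimensional $U(1)$ lattice gauge theory for all values of the coupling constant*, Comm. Math. Phys. 82 (1982).
12. B. Laslier and E. Lubetzky, *Tilted Solid-On-Solid is liquid: scaling limit of SOS with a potential on a slope*, arXiv:2409.08745.
13. J. Moser, *A stability theorem for minimal foliations on a torus*, Ergodic Theory Dynam. Systems 8 (1988).
14. S. Sheffield, *Random surfaces*, Astérisque 304 (2005).
15. M. Talagrand, *Transportation cost for Gaussian and other product measures*, Geom. Funct. Anal. 6 (1996).
16. T. S. Tomar, *Area law for three-dimensional $U(1)$ lattice gauge theory with the Wilson action at every coupling*, arXiv:2611.38488.
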